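\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\cWF}{\overline{\mathrm{WF}}}
\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Wavefront Sets and Hermitian Forms]{Wavefront Sets and Hermitian Forms over Rational Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
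Let $G$ be a unitary, symplectic or special orthogonal group over a $p$-adic field $F$. We prove that, for large $p$, the wavefront set of every regular supercuspidal representation of $G$ contains a nilpotent orbit with at most three Jordan blocks, or at most four if $G$ is even orthogonal. These bounds do not depend on the rank, and they are optimal. For every $p$, including $p=2$, they hold for a set of representations of Plancherel density one. The proof describes the asymptotic cone of an adjoint orbit in terms of Hermitian lattices over a polynomial ring. The least number of Jordan blocks becomes the least rank of such a lattice, which we bound by means of the theorem of Parimala--Suresh and Leep on the $u$-invariant of $p$-adic function fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$, with uniformizer $\varpi$. Let $G$ be the unitary, symplectic or special orthogonal group of an $N$-dimensional space $V$, and let $\g$ be its Lie algebra. We do not assume that $G$ is quasisplit, and we identify groups with their $F$-points. Near the identity, the character of an irreducible smooth representation $\pi$ of $G$ has the expansion of R.~Howe and Harish-Chandra (\cite{HC99})
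\begin{equation}\label{LCE}
\Theta_\pi\circ\exp=\sum_{\CO}c_\CO(\pi)\,\widehat{\mu}_\CO ,
\end{equation}
where $\CO$ runs over the nilpotent $G$-orbits in $\g$. The orbits with $c_\CO(\pi)\neq0$ form the wavefront set $\WF_{\rm tr}(\pi)$. By the theorem of C.~M\oe glin and J.-L.~Waldspurger (\cite{MW87}, and \cite{Va14} for $p=2$), its maximal members are also the maximal orbits for which $\pi$ has a generalized Whittaker model. Thus $\pi$ is generic exactly when a regular orbit occurs. A basic problem is to find how far from generic the members of a generic $L$-packet can be.

D.~Jiang, D.~Liu and L.~Zhang (\cite{JLZ22}) conjecture that the maximal orbits are obtained from consecutive descents of the enhanced $L$-parameter, each descent contributing one Jordan block. They carry out these descents over $\mathbb{R}$ and leave the non-archimedean case open. The comparison with characters of real groups is made in \cite{JLLMZ26}, and the analogous method for finite groups is developed by Z.~Wang (\cite{Wan26}).

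Over $p$-adic fields, much less is known about the shape of the answer. D.~Ciubotaru and E.~Okada (\cite{CO23}) compute it for unramified toral supercuspidal representations. C.-C.~Tsai (\cite{Ts23}) gives an algorithm for the regular supercuspidal representations of T.~Kaletha (\cite{Kal19}), and shows that the maximal orbits need not lie in one geometric orbit (\cite{Ts23,Ts24}). The upper bounds of \cite{CK24,HLLS24,AC26} impose no condition on these representations, whose parameters are trivial on the Deligne $\mathrm{SL}_2$. In the other direction, M\oe glin (\cite{M96}) proves that the maximal orbits of a tempered representation are $F$-distinguished. Each block size then occurs at most four times, so there are $O(\sqrt N)$ blocks. To our knowledge, no better general bound was available for regular supercuspidal representations.

In this paper we obtain a bound that is independent of $N$. Let $b(\pi)$ be the least number of Jordan blocks of an orbit in $\WF_{\rm tr}(\pi)$. Passing to a larger orbit does not increase the number of blocks, so $b(\pi)$ is attained at a maximal orbit, for both the rational and the geometric order. Put
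\[
b_G=\begin{cases}4,&\text{if $G$ is even orthogonal},\\ 3,&\text{otherwise.}\end{cases}
\]
We say that \emph{$p$ is large} if it exceeds the bound, depending on $N$ and on the ramification index of $F$, under which the character formula of \cite{FKS23} holds.

\begin{thm}[Three Blocks]\label{thmA}
Assume that $p$ is large. Every regular supercuspidal representation $\pi$ of $G$ satisfies $b(\pi)\le b_G$. In each of the unitary, symplectic, odd orthogonal and even orthogonal families, equality occurs in every possible dimension $N\ge10$.
\end{thm}

Regular supercuspidal representations are the closest $p$-adic analogues of real discrete series, but Theorem \ref{thmA} has no real counterpart. The holomorphic discrete series of $\mathrm{Sp}_{2n}(\mathbb{R})$ has wavefront partition $[2^n]$. Some hypothesis on $\pi$ is also necessary, since for unipotent supercuspidal representations the number of blocks grows like $\sqrt N$ (\cite{CMBO22}).

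\begin{cor}\label{corA}
Let $p$ and $\pi$ be as in Theorem \ref{thmA}.
\begin{enumerate}
\item The Zariski closure of the union of the orbits in $\WF_{\rm tr}(\pi)$ contains every nilpotent element whose blocks have size at most $N/b_G$.
\item The Gelfand--Kirillov dimension of $\pi$ is at least $\frac12(\dim G-b_G\rk G)$, where $\rk G$ is the absolute rank.
\item For some $p_1\ge N/b_G$, the representation $\pi$ has a nonzero twisted Jacquet module of Bessel or Fourier--Jacobi type for the partition $[p_1,1^{N-p_1}]$.
\end{enumerate}
\end{cor}

For comparison, a generic representation has Gelfand--Kirillov dimension $\frac12(\dim G-\rk G)$.

Our second theorem has no restriction on $p$ and uses no construction of representations. Fix a sufficiently small lattice $L\subset\g$ and put $K_m=\exp(\varpi^{2m}L)$. If $\mu_{\rm Pl}$ is the Plancherel measure, then
\[
d\mu_m(\pi)=\vol(K_m)\,\dim\pi^{K_m}\,d\mu_{\rm Pl}(\pi)
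\]
is a probability measure on the tempered dual of $G$.

\begin{thm}[Density One]\label{thmB}
For every $p$, the $\mu_m$-measure of $\{\pi\mid b(\pi)\le b_G\}$ tends to $1$ as $m\to\infty$. The same holds after conditioning $\mu_m$ on the set of supercuspidal representations.
\end{thm}

Both theorems come from a result on the Lie algebra. For $X\in\g$, let $\Cone(X)$ be the asymptotic cone of its $G$-orbit, and let $b(X)$ be the least number of Jordan blocks of an element of $\Cone(X)$. Let $d(X)$ be the largest dimension of an eigenspace of $X$ on $V$, over an algebraic closure.

\begin{thm}[Asymptotic Cones]\label{thmC}
Let $p$ be arbitrary and let $X\in\g$.
\begin{enumerate}
\item $b(X)$ is the least rank of a Hermitian lattice that presents $X$, in the sense of Definition \ref{def:present}.
\item $d(X)\le b(X)\le d(X)+4$.
\item If $X$ is regular semisimple, then $b(X)\le b_G$.
\end{enumerate}
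\end{thm}

Let us explain the method. The pair $(V,X)$ is the discriminant module of many Hermitian lattices over a polynomial ring. Taking leading terms at infinity turns each such lattice into a nilpotent element, and Theorem \ref{thm:lattice} shows that this produces exactly $\Cone(X)$. A lattice of rank at least five is isotropic, by the theorem of R.~Parimala and V.~Suresh and of D.~Leep (Theorem \ref{thm:u}). One can then remove a hyperbolic plane without changing the discriminant module. In this way one never has to follow the successive depths of $X$.

Several ingredients are borrowed. The relation between operators, torsion forms and lattices is classical (see \cite{Sch85}). The least size of a Hermitian presentation matrix is studied in knot theory, over $\mathbb{R}[t^{\pm1}]$ by M.~Borodzik and S.~Friedl (\cite{BF14}). The description of transversal slices by polynomial matrices goes back, for general linear groups, to I.~Mirkovi\'c and M.~Vybornov (\cite{MV03}). The approximate invariance of $K$-types used for Theorem \ref{thmB} is an idea of Howe, which also underlies the proof of \eqref{LCE}.

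We do not prove the conjecture of \cite{JLZ22}, and we do not use it. Together with Theorem \ref{thmA}, it predicts that the enhanced parameter of a regular supercuspidal representation can be exhausted in at most $b_G$ descents. We also leave open whether $b(\pi)\le b_G$ for every tempered $\pi$ whose parameter is trivial on $\mathrm{SL}_2$.

The paper is arranged as follows. Section \ref{sec:cones} relates wavefront sets to asymptotic cones. Section \ref{sec:lattices} describes the cones by lattices. Section \ref{sec:rank} proves Theorem \ref{thmC} and shows that $b_G$ is optimal. Section \ref{sec:rsc} proves Theorem \ref{thmA} and Corollary \ref{corA}, and Section \ref{sec:allp} proves Theorem \ref{thmB}.

\section{Classical Groups and Asymptotic Cones}\label{sec:cones}

\subsection{Classical groups}

Let $E$ be $F$ or a quadratic field extension $F(\delta)$ with $\delta^2\in F$. Write $a\mapsto\bar a$ for the identity or the conjugation, respectively. Let $V$ be an $N$-dimensional $E$-vector space with a non-degenerate $\epsilon$-Hermitian form $\langle\ ,\ \rangle$, linear in the first variable. If $E\ne F$, we take $\epsilon=1$. The group $G$ is the identity component of the isometry group of $V$.

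Put $\eta=-1$ if $E=F$, and $\eta=1$ otherwise. After multiplication by $\delta$ in the unitary case, we have
\[
\g=\{X\in\mathrm{End}_E(V)\mid \langle Xv,v'\rangle=\eta\langle v,Xv'\rangle\}.
\]
We identify $\g$ with its Pontryagin dual by a non-degenerate invariant form $\kappa$ and a nontrivial additive character $\psi$ of $F$.

\subsection{Cones and Slodowy slices}

For $X\in\g$, define $\Cone(X)$ to be the set of limits of convergent sequences $s_j^2\Ad(g_j)X$, where $g_j\in G$ and $s_j\to0$ in $F^\times$. It is a closed union of nilpotent orbits, and it contains $0$. If $X$ is nilpotent, it is the closure of the orbit of $X$.

Let $e$ be nilpotent, with $\mathfrak{sl}_2$-triple $(e,h,f)$ and corresponding cocharacter $\lambda$. Let $S_e=e+\g^f$ be the Slodowy slice. The map $G\times S_e\to\g$ is a submersion. The operators
\[
c_s=s^2\Ad(\lambda(s))^{-1}\qquad(s\in F^\times)
\]
fix $e$ and act on $\g^f$ with positive weights.

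\begin{lem}\label{lem:slice}
One has $e\in\Cone(X)$ if and only if $X\in\Ad(G)S_e$.
\end{lem}

\begin{proof}
The set $\Ad(G)S_e$ is an open neighborhood of $e$ that is stable under $G$ and under multiplication by squares. This gives one implication. Conversely, $c_s(Y)\to e$ as $s\to0$ for every $Y\in S_e$.
\end{proof}

\subsection{Cones and characters}

Let $\cWF(\pi)\subset\g$ be the union of the closures of the orbits in $\WF_{\rm tr}(\pi)$. Let $\mu_X$ be an invariant measure on the orbit of $X$. The next lemma is well known; compare \cite[\S2]{Ts23}.

\begin{lem}\label{lem:germ}
Suppose that $\Theta_\pi\circ\exp=c\,\widehat\mu_X$ near $0$, with $X$ regular semisimple and $c\ne0$. Then $\cWF(\pi)=\Cone(X)$, and so $b(\pi)=b(X)$.
\end{lem}

\begin{proof}
Let $U\subset\g$ be compact and open. As $s\to0$, the support of the Fourier transform of the characteristic function of $s^{-2}U$ shrinks to $0$. Hence, for small $s$,
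\begin{equation}\label{scaled}
c\,\mu_X(s^{-2}U)=\sum_\CO c_\CO(\pi)\,|s|^{-\dim\CO}\mu_\CO(U).
\end{equation}
The left side is nonzero exactly when $s^2\Ad(G)X$ meets $U$. Take $U$ to be a small neighborhood of a nilpotent element $e$. If $e\notin\cWF(\pi)$, the right side vanishes, so $e\notin\Cone(X)$. If $e$ lies in a maximal orbit of $\WF_{\rm tr}(\pi)$ for the rational order, the right side has exactly one nonzero term, so $e\in\Cone(X)$. The lemma follows because $\Cone(X)$ is closed.
\end{proof}

The same argument shows that $\Cone(X)$ is determined by the Shalika germs at $X$. It is therefore locally constant on the regular semisimple set.

\section{Hermitian Lattices}\label{sec:lattices}

\subsection{Presentations}

Put $R=E[t]$ and $\CK=E(t)$. Extend the involution of $E$ to an involution $*$ of $\CK$ by $t^*=\eta t$. The fixed rings are $R_0=F[u]$ and $\CK_0=F(u)$, and $R=R_0\oplus R_0\theta$ with $\theta^*=-\theta$, where
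\[
(u,\theta)=\begin{cases}(t,\delta),&\text{if }E\ne F,\\ (t^2,t),&\text{if }E=F.\end{cases}
\]
In particular, $\CK/\CK_0$ is a quadratic extension in all cases. Put $\epsilon'=\epsilon\eta$. This sign is $-1$ for orthogonal groups and $+1$ otherwise.

We expand elements $a\in\CK$ as Laurent series in $t^{-1}$. We write $\deg a$ for the degree in $t$, and $\res a$ for the coefficient of $t^{-1}$. Note that $\res(a^*)=\eta\,\overline{\res a}$.

By a \emph{lattice} in this section and the next, we mean a free $R$-module $\Lambda$ of finite rank with an $\epsilon'$-Hermitian form $H\colon\Lambda\times\Lambda\to R$ that is non-degenerate on $W=\Lambda\otimes_R\CK$. Its dual and its discriminant module are
\[
\Lambda^\vee=\{x\in W\mid H(x,\Lambda)\subset R\},\qquad D(\Lambda)=\Lambda^\vee/\Lambda .
\]
The $E$-dimension of $D(\Lambda)$ is the degree of the Gram determinant of $\Lambda$.

The form $\res H$ on $D(\Lambda)$ is $\epsilon$-Hermitian, and $\res H(tx,y)=\eta\res H(x,ty)$. It is non-degenerate. Indeed, if $x\in\Lambda^\vee$ represents an element of its radical, then $\res(t^rH(x,y))=0$ for all $r\ge0$ and $y\in\Lambda^\vee$. Thus $H(x,\Lambda^\vee)\subset R$ and $x\in\Lambda$.

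\begin{defn}[Presentation]\label{def:present}
A lattice $\Lambda$ \emph{presents} $X\in\g$ if there is an isometry $(D(\Lambda),\res H)\cong V$ that carries multiplication by $t$ to $X$.
\end{defn}

Equivalently, regard $V$ as an $R$-module through $X$. Then $\Lambda$ presents $X$ if $D(\Lambda)$, with the $\CK/R$-valued form induced by $H$, is isomorphic to $V$ with the form
\begin{equation}\label{linking}
\beta_X(v,v')=\sum_{r\ge0}\langle X^rv,v'\rangle\,t^{-r-1}\pmod R .
\end{equation}

\subsection{Leading terms}

\begin{defn}[Weight]
A \emph{weight} on $W$ is a function of the form
\[
w\Bigl(\sum_i c_ix_i\Bigr)=\max_i\,(2\deg c_i+a_i),
\]
where $x_1,\dots,x_k$ is a $\CK$-basis of $W$ and the $a_i$ are integers such that
\begin{equation}\label{weight}
2\deg H(x_i,x_j)\le a_i+a_j,\qquad \deg\det\bigl(H(x_i,x_j)\bigr)=\sum_i a_i .
\end{equation}
\end{defn}

Weights exist. Since $*$ is nontrivial, $W$ has an orthogonal basis, and one may take $a_i=\deg H(x_i,x_i)$.

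A weight defines an increasing filtration of $W$, and multiplication by $t$ raises weights by $2$. Write $[x]\in\gr W$ for the symbol of $x\ne0$. The module $\gr W$ is free over $E[t^{\pm1}]$ on the $[x_i]$. We have $2\deg H(x,y)\le w(x)+w(y)$ for all $x,y$. Define $\gr H([x],[y])$ to be the term of degree $(w(x)+w(y))/2$ in $H(x,y)$, which is zero if this number is not an integer. By the second condition in \eqref{weight}, the form $\gr H$ is non-degenerate.

\begin{lem}\label{lem:gr}
The module $\gr\Lambda$, with the form $\gr H$, is a lattice of the same rank as $\Lambda$, and $\gr(\Lambda^\vee)=(\gr\Lambda)^\vee$.
\end{lem}

\begin{proof}
The weights of nonzero elements of $\Lambda$ are bounded below. Hence $\gr\Lambda$ is a finitely generated graded $R$-submodule of $\gr W$, and it has a homogeneous basis with at most $k$ elements. Lift this basis to elements $y_i\in\Lambda$. By induction on the weight, the $y_i$ generate $\Lambda$. So there are exactly $k$ of them, they form a basis of $\Lambda$, and their symbols are linearly independent. The form $\gr H$ is $R$-valued on $\gr\Lambda$, because its values on symbols are terms of polynomials.

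Let $(y_i^\vee)$ be the dual basis of $\Lambda^\vee$. The element $\gr H([y_i^\vee],[y_j])$ is a homogeneous term of $H(y_i^\vee,y_j)$. It is therefore zero for $j\ne i$. By non-degeneracy it is nonzero for $j=i$, and so equals $1$. Thus the $[y_i^\vee]$ form the basis dual to the $[y_j]$. Since they are linearly independent, no cancellation of leading terms occurs in a sum $\sum c_iy_i^\vee$. They therefore generate $\gr(\Lambda^\vee)$.
\end{proof}

\subsection{Description of the cone}

\begin{thm}\label{thm:lattice}
Let $X\in\g$.
\begin{enumerate}
\item If $\Lambda$ presents $X$, then for every weight the lattice $\gr\Lambda$ presents an element of $\Cone(X)$.
\item Every $e\in\Cone(X)$ arises in this way, from a lattice whose rank is the number of Jordan blocks of $e$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Identify $V$ with $\Lambda^\vee/\Lambda$. Let $V_{\le j}$ be the image of $\{x\in\Lambda^\vee\mid w(x)\le j-1\}$. This is a finite filtration of $V$, and $XV_{\le j}\subset V_{\le j+2}$. If $i+j<0$, the values of $H$ on the corresponding subspaces of $\Lambda^\vee$ have degree less than $-1$. Hence $\langle V_{\le i},V_{\le j}\rangle=0$.

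By Lemma \ref{lem:gr}, we have $\gr V=D(\gr\Lambda)$. The pairing induced by $\langle\ ,\ \rangle$ between $\gr_jV$ and $\gr_{-j}V$ is $\res\gr H$, so it is perfect. It follows that $V_{\le j}^\perp=V_{\le-j-1}$. Such a filtration has a splitting $V=\bigoplus V_j$ with $V_i\perp V_j$ for $i+j\ne0$. Let $\gamma$ be the cocharacter of $G$ that acts on $V_j$ with weight $j$, and let $e\in\g$ be the component of $X$ of degree $2$. Then
\[
e=\lim_{s\to0}s^2\Ad(\gamma(s))^{-1}X\in\Cone(X).
\]
The splitting is an isometry $V\cong D(\gr\Lambda)$ that carries $e$ to multiplication by $t$.

(2) By Lemma \ref{lem:slice} we may assume that $X\in S_e$. Grade $V$ by the eigenvalues of $h$. Then $e$ has degree $2$, and $X-e$ has only components of degree at most $0$. Let $p_1,\dots,p_k$ be the sizes of the blocks of $e$, and choose a basis $v_1,\dots,v_k$ of $\ker f$ with $v_i$ of degree $1-p_i$. The vectors $e^rv_i$ with $0\le r<p_i$ form a basis of $V$. By triangularity, so do the vectors $X^rv_i$.

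Define an $\epsilon'$-Hermitian form $H$ on $\CK^k$, with standard basis $(x_i)$, by
\[
H(x_i,x_j)=\sum_{r\ge0}\langle X^rv_i,v_j\rangle\,t^{-r-1}.
\]
By degrees, $\langle X^rv_i,v_j\rangle$ vanishes if $2(r+1)<p_i+p_j$, and equals $\langle e^rv_i,v_j\rangle$ if $2(r+1)=p_i+p_j$. The latter number is zero when $p_i\ne p_j$, since different $\mathfrak{sl}_2$-isotypic components are orthogonal. On the $v_i$ with $p_i$ equal to a given $a$, the form $\langle e^{a-1}v_i,v_j\rangle$ is non-degenerate. Hence \eqref{weight} holds with $a_i=-p_i$. In particular, the Gram determinant of $(x_i)$ has degree $-N$.

Let $\Lambda$ be the kernel of the surjection $R^k\to V$ given by $t^rx_i\mapsto X^rv_i$. Modulo $R$, the form $H$ on $R^k$ is the pullback of \eqref{linking}. So $\Lambda$ is a lattice and $R^k\subset\Lambda^\vee$. As $\Lambda$ has codimension $N$ in $R^k$, its Gram determinant has degree $2N-N=N$. Thus $\dim_E D(\Lambda)=N$ and $\Lambda^\vee=R^k$. This shows that $\Lambda$ presents $X$.

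For the weight defined by $a_i=-p_i$, the filtration constructed in (1) is the filtration of $V$ by the eigenvalues of $h$. Therefore $\gr\Lambda$ presents $e$.
\end{proof}

\section{Presentations of Small Rank}\label{sec:rank}

\subsection{Removing hyperbolic planes}

The following theorem is due to Parimala and Suresh for odd $p$ (\cite{PS10}). For all $p$ it is due to Leep (\cite{Le13}), who builds on work of D.~R.~Heath-Brown (\cite{HB10}); see also \cite{PS14}.

\begin{thm}\label{thm:u}
Every quadratic form in at least nine variables over $F(u)$ is isotropic.
\end{thm}

If $H$ is an $\epsilon'$-Hermitian form of rank $k$ over $\CK$, then $H(x,x)$ or $\theta H(x,x)$ is a quadratic form in $2k$ variables over $\CK_0$. So $H$ is isotropic when $k\ge5$. We write $\mathbb{H}$ for the hyperbolic plane, with Gram matrix
$B=\left(\begin{smallmatrix}0&1\\ \epsilon'&0\end{smallmatrix}\right)$, over any of the rings below.

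\begin{prop}\label{prop:cancel}
Let $\Lambda$ be a lattice of rank $k$ that presents $X$. Suppose that $k\ge d(X)+5$, or that $X$ is regular semisimple and $k\ge5$. Then some lattice of rank $k-2$ presents $X$.
\end{prop}

\begin{proof}
For a nonzero prime $\p$ of $R_0$, a subscript $\p$ denotes $\p$-adic completion. We first show that
\begin{equation}\label{localsplit}
\Lambda_\p\cong\Lambda'(\p)\perp\mathbb{H}
\end{equation}
for some $\epsilon'$-Hermitian $R_\p$-module $\Lambda'(\p)$.

Let $J$ be the Jacobson radical of $R_\p$, and put $A=R_\p/J$. The radical of the reduced form on $\Lambda_\p/J\Lambda_\p$ is the kernel of
\[
\Lambda_\p/J\Lambda_\p\longrightarrow\Lambda_\p^\vee/J\Lambda_\p^\vee .
\]
The cokernel of this map is $V_\p/JV_\p$. Thus the rank $d$ of the radical is the dimension of the eigenspace of $X$ at a point above $\p$. The non-degenerate quotient has rank $k-d$, and we claim that it contains $\mathbb{H}$. The field $R_0/\p$ is a finite extension of $F$, so quadratic forms in five variables over it are isotropic. There are three cases.

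\smallskip
\noindent{\bf Case 1.} $E\ne F$ or $\p\ne(u)$. Then $A$ is a quadratic \'etale algebra over $R_0/\p$. After scaling by $\theta$ if necessary, the reduced form is Hermitian. It contains $\mathbb{H}$ if $k-d\ge3$. For regular semisimple $X$ we have $d\le1$.

\noindent{\bf Case 2.} $G$ is symplectic and $\p=(u)$. Then $A=F$ and the reduced form is symmetric. It contains $\mathbb{H}$ if $k-d\ge5$. For regular semisimple $X$ we have $d=0$.

\noindent{\bf Case 3.} $G$ is orthogonal and $\p=(u)$. Then $A=F$ and the reduced form is alternating. It contains $\mathbb{H}$ if $k-d>0$. For regular semisimple $X$ we have $d\le2$.
\smallskip

Under either hypothesis the claim follows. Lift a hyperbolic pair to $\Lambda_\p$. Its Gram matrix $B'$ is congruent to $B$ modulo $J$. The binomial series for $(B^{-1}B')^{-1/2}$ converges $J$-adically, and gives a change of basis that turns $B'$ into $B$. The resulting plane is unimodular, hence an orthogonal summand. This proves \eqref{localsplit}.

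By Theorem \ref{thm:u}, we can write $W=W'\perp\mathbb{H}$ over $\CK$. By Witt cancellation over $\CK_\p$, we may regard $\Lambda'(\p)$ as a full $R_\p$-submodule of $W'_\p$. (When $\CK_\p$ is a product of two fields, forms of equal rank are isometric.)

Fix a finitely generated full $R$-submodule $M\subset W'$. Let $\Sigma$ be the finite set of primes at which $M$ is not self-dual or $V_\p\ne0$. Since $R_0$ is a principal ideal domain, there is a finitely generated full $R_0$-submodule $\Lambda'\subset W'$ whose completion is $\Lambda'(\p)$ for $\p\in\Sigma$ and $M_\p$ otherwise. It is stable under $R$ and the form is $R$-valued on it, because this holds in every completion. Finally,
\[
D(\Lambda')=\bigoplus_{\p\in\Sigma}D(\Lambda'(\p))\cong\bigoplus_{\p\in\Sigma}D(\Lambda_\p)=D(\Lambda),
\]
compatibly with the $\CK/R$-valued forms.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

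If a lattice of rank $k$ presents an operator on $V$, then $V$ is generated by $k$ elements under that operator. A nilpotent operator presented in rank $k$ therefore has at most $k$ blocks. Part (1) now follows from Theorem \ref{thm:lattice}. The same remark, applied to $X$, gives $d(X)\le b(X)$.

Theorem \ref{thm:lattice}(2), with $e=0$, gives a presentation of $X$ of rank $N$. Repeated use of Proposition \ref{prop:cancel} gives one of rank at most $d(X)+4$. This proves (2).

Let $X$ be regular semisimple. Proposition \ref{prop:cancel} reduces the rank of any presentation to at most $4$, without changing its parity. This proves (3) for orthogonal groups, since we may start from rank $N$. In the other cases $\epsilon'=1$. We may then add the rank one lattice with Gram matrix $(1)$, whose discriminant module is zero. So we can start from odd rank, and we end in rank at most $3$. \qed

\subsection{Optimality}

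\begin{prop}\label{prop:sharp}
Let $p$ be odd. In each of the four families and each possible dimension $N\ge10$, there are a group $G$ and a regular elliptic $X\in\g$ with $b(X)=b_G$.
\end{prop}

\begin{proof}
In the orthogonal cases, choose $V$ with anisotropic kernel of dimension $b_G$. For any $\mathfrak{sl}_2$-triple, $V$ is Witt equivalent to $\ker h$, whose dimension is the number of odd blocks. So every nilpotent element has at least $b_G$ blocks, and any regular elliptic $X$ will do.

Now let $\epsilon'=1$. Put $n=N$ in the unitary case and $n=N/2$ in the symplectic case, so that $n\ge5$. Write $\theta^2=\Delta(u)$, and choose $u_0\in F^\times$ such that $\Delta(u_0)$ is not a square. Let $\omega$ be the quadratic character of $F^\times$ attached to $F(\sqrt{\Delta(u_0)})$. Introduce the coordinate $x$ by $u=u_0(1+\varpi^2x)$. We use repeatedly that principal units are squares.

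Choose distinct $a_1,\dots,a_n\in F$ with
\[
a_1=0,\qquad a_2=\varpi^3,\qquad a_3=1,\qquad a_4=1+\varpi^3 .
\]
We require that $a_5$ has valuation $1$ or $2$ and $\omega(-a_5)=-1$, and that $a_i$ has valuation $-1$ for $i\ge6$. Choose $h_i\in F^\times$ with $\omega(-h_1h_2)=\omega(-h_3h_4)=-1$. Let $(V,X)$ be presented by the diagonal lattice with entries $(x-a_i)/h_i$. Each $R/(x-a_i)$ is a quadratic field extension of $F$, so $X$ is regular elliptic. Put $P=\prod_i(x-a_i)$.

Suppose that $b(X)\le2$. After adding the lattice $(1)$ if necessary, we have a presentation $\Lambda$ of rank $2$. Its Gram determinant is $cP$ for some $c\in F^\times$. Choose $y\in\Lambda^\vee$ lifting the sum of the standard generators of $V$. Then $H(y,y)\equiv\sum_i h_i/(x-a_i)$ modulo $R$. So
\[
H(y,y)=Q/P,\qquad Q\in F[x],\qquad Q(a_i)=h_iP'(a_i).
\]
Comparing determinants, we find that $H$ is equivalent over $\CK$ to
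\[
(Q/P)\,(zz^*+cP\,z'z'^*).
\]

Let $g$ be a monic irreducible factor of $Q$ of odd multiplicity, with a root $\alpha$ satisfying $|\alpha|\le1$. We claim that $-cP(\alpha)$ is a norm from $R/gR$ to $F(\alpha)$. Otherwise, all nonzero values of $zz^*+cPz'z'^*$ would have even $g$-adic valuation, and all nonzero values $H(v,v)$ would have odd valuation. This is impossible, since $\Lambda$ is self-dual at $g$. As $R/gR\cong F(\alpha)\otimes_F F(\sqrt{\Delta(u_0)})$, the claim says that
\begin{equation}\label{normcond}
\omega\bigl(\mathrm{N}_{F(\alpha)/F}(-cP(\alpha))\bigr)=1 .
\end{equation}

Write $P=(x-a_1)(x-a_2)P_1$. Write $Q=Q_0Q_1$, where $Q_0$ is the monic factor whose roots are those in the disc $|x|\le|\varpi^3|$. For $\alpha$ in this disc, $P_1(\alpha)/P_1(a_1)$ is a principal unit. Hence, for $g\mid Q_0$ of odd multiplicity, \eqref{normcond} reads
\[
\omega(g(a_1)g(a_2))=\omega(-cP_1(a_1))^{\deg_x g}.
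\]
Also $Q_1(a_2)/Q_1(a_1)$ is a principal unit. Multiplying over the factors of $Q_0$ gives
\[
\omega(-cP_1(a_1))^{\deg_xQ_0}=\omega(Q(a_1)Q(a_2))=\omega(-h_1h_2)=-1 .
\]
Therefore $\omega(-cP_1(a_1))=-1$. The same argument applies to $a_3,a_4$, so that
\[
\omega\Bigl(\prod_{i\ne1,2}(a_1-a_i)\Bigr)=\omega\Bigl(\prod_{i\ne3,4}(a_3-a_i)\Bigr).
\]
Modulo squares, these two products are $\prod_{i\ge5}(-a_i)$ and $\prod_{i\ge6}(-a_i)$. This contradicts $\omega(-a_5)=-1$.
\end{proof}

\section{Regular Supercuspidal Representations}\label{sec:rsc}

In this section $p$ is large.

\subsection{Proof of Theorem \ref{thmA}}

A regular supercuspidal representation $\pi$ is attached to a tame elliptic maximal torus $T$ and a regular character $\vartheta$ of $T$ (\cite{Kal19}). We use the character formula \cite[Theorem 4.3.5]{FKS23} only near the identity; see also \cite{KM06} and \cite[\S4.1]{Ts24}. It says that
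\[
\Theta_\pi\circ\exp=c\,\widehat\mu_X\quad\text{near }0,\qquad c\ne0,
\]
where $X\in\mathrm{Lie}(T)$ is regular semisimple and satisfies $\vartheta(\exp Z)=\psi(\kappa(X,Z))$ for $Z\in\mathrm{Lie}(T)$ of positive depth. By Lemma \ref{lem:germ} and Theorem \ref{thmC}, we obtain $b(\pi)=b(X)\le b_G$.

For the last assertion, let $X_0$ be given by Proposition \ref{prop:sharp}, and let $T$ be its centralizer. Extend $\exp Z\mapsto\psi(\kappa(s^{-2}X_0,Z))$ from the positive depth subgroup to a character $\vartheta$ of $T$. For small $s$, every root takes a value of negative valuation on $s^{-2}X_0$, so $\vartheta$ is regular. The element $X$ attached to $\vartheta$ differs from $s^{-2}X_0$ by an element of a fixed bounded set. Since the cone is locally constant, $\Cone(X)=\Cone(s^2X)=\Cone(X_0)$ for small $s$. Thus $b(\pi)=b_G$. \qed

\subsection{Proof of Corollary \ref{corA}}

Let $e$ lie in a maximal orbit of $\WF_{\rm tr}(\pi)$ with partition $[p_1,\dots,p_k]$, where $k\le b_G$. The orbit is $F$-distinguished by \cite{M96}. So the $p_i$ are all even in the symplectic case and all odd in the orthogonal case. In every case $V$ is an orthogonal sum of irreducible $\mathfrak{sl}_2$-modules.

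We have $p_1+\dots+p_j\ge jN/b_G$ for $j\le k$. This gives (1), by the dominance order.

Let $\sigma$ be the sum of the squares of the parts of the transposed partition, so that $\sigma\le kN$. The centralizer of $e$ has dimension $\sigma$, $\sigma/2$ or $(\sigma-k)/2$ in the unitary, symplectic or orthogonal case, respectively. Each of these is at most $b_G\rk G$. The Gelfand--Kirillov dimension is half the largest dimension of an orbit in $\WF_{\rm tr}(\pi)$, so (2) follows.

For (3), write $e=e_1+e'$, where $e_1$ is the restriction of $e$ to a summand of dimension $p_1\ge N/b_G$. The cocharacter of $e'$ centralizes $h$ and contracts $e$ to $e_1$. So $e_1$ lies in the closure of the $Z_G(h)$-orbit of $e$. In this situation, \cite[Theorem A]{GGS17} says that a representation with a generalized Whittaker model for $e$ also has one for $e_1$. The model for $e$ is nonzero by \cite{MW87}, and $e_1$ has partition $[p_1,1^{N-p_1}]$. \qed

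\section{Arbitrary Residue Characteristic}\label{sec:allp}

\subsection{$K$-types}

We use Howe's Kirillov theory in a form that is valid also for $p=2$ (\cite{H77}, \cite[\S17]{HC99}; see also \cite{BS08}). For a suitable small lattice $L\subset\g$, the sets $K'=\exp(\frac12L)$ and $K=\exp L$ are compact open subgroups, $K'$ normalizes $L$, and $\exp$ preserves Haar measure. Let $L^\perp$ be the annihilator of $L$. For a $K'$-orbit $\Omega\subset\g/L^\perp$, define a function on $K$ by
\[
\varepsilon_\Omega(\exp Z)=\vol(K)^{-1}\sum_{Y\in\Omega}\psi(-\kappa(Y,Z)).
\]
The result we need is that the $\varepsilon_\Omega$ are mutually orthogonal idempotents under convolution.

For an irreducible smooth representation $\pi$, consider the function
\[
\nu_\pi(Y)=\int_L\Theta_\pi(\exp Z)\,\psi(-\kappa(Y,Z))\,dZ .
\]
On $\Omega$ it is a positive multiple of $\tr\pi(\varepsilon_\Omega)$. Hence $\nu_\pi\ge0$. Let $\Sigma(\pi)\subset\g$ be its support, which is stable under $\Ad(K)$.

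\begin{lem}\label{lem:approx}
For each $g\in G$ there is a lattice $B_g\subset\g$ such that $\Ad(g)\Sigma(\pi)\subset\Sigma(\pi)+B_g$ for every $\pi$.
\end{lem}

\begin{proof}
Replacing $L$ by a sublattice $L'$ in the definition of $\nu_\pi$ averages $\nu_\pi$ over $L'^\perp$, up to a positive constant. By positivity, the new function has support $\Sigma(\pi)+L'^\perp$. Apply this to $L'=L\cap\Ad(g)L$ and to $\Ad(g)^{-1}L'$. The invariance of $\Theta_\pi$ gives
\[
\Ad(g)\Sigma(\pi)+L'^\perp=\Sigma(\pi)+L'^\perp .
\]
We may take $B_g=L'^\perp$.
\end{proof}

The next proposition shows that a single $K$-type gives a lower bound for the wavefront set. The point is that $m_0$ does not depend on $\pi$.

\begin{prop}\label{prop:onescale}
Let $e$ be nilpotent, and let $C\subset\Ad(G)S_e$ be compact. There is an integer $m_0$ with the following property. If $\pi$ is irreducible and $\Sigma(\pi)$ meets $\varpi^{-2m}C$ for some $m\ge m_0$, then $e\in\cWF(\pi)$.
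\end{prop}

\begin{proof}
Let $M$ be a lattice in $\g^f$ that is the sum of its weight components. Then $U=\Ad(K)(e+M)$ is compact and open in $\g$. As $M$ grows, the $G$-conjugates of these sets cover $\Ad(G)S_e$. By compactness, it is enough to treat the case where $\Ad(g_0)C\subset U$ for some $g_0$ and $M$.

Put $g=\lambda(\varpi)^{-1}$. Choose $m_0$ so that $U$ is stable under translation by $\varpi^{2m_0}B_{g_0}$ and by $\varpi^{2m_0}B_g$. If $m\ge m_0$ and $\Sigma(\pi)$ meets $\varpi^{-2m}C$, then it meets $\varpi^{-2m}U$, by Lemma \ref{lem:approx} for $g_0$. Being stable under $\Ad(K)$, it contains $\varpi^{-2m}Y$ for some $Y\in e+M$. Now
\[
\Ad(g)(\varpi^{-2m}Y)=\varpi^{-2m-2}c_\varpi(Y)\in\varpi^{-2m-2}U .
\]
By Lemma \ref{lem:approx} for $g$, the set $\Sigma(\pi)$ meets $\varpi^{-2m-2}U$. By induction it meets $\varpi^{-2j}U$ for all $j\ge m$.

The integral of $\nu_\pi$ over $\varpi^{-2j}U$ is therefore positive. For large $j$, it equals the right side of \eqref{scaled} with $s=\varpi^j$, up to a normalizing constant. So some $\CO\in\WF_{\rm tr}(\pi)$ meets $U$, and hence meets $S_e$. By Lemma \ref{lem:slice}, we have $e\in\overline\CO$.
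\end{proof}

\begin{cor}\label{cor:onescale}
Let $C\subset\g$ be a compact set of regular semisimple elements. For all sufficiently large $m$, every irreducible $\pi$ for which $\Sigma(\pi)$ meets $\varpi^{-2m}C$ satisfies $b(\pi)\le b_G$.
\end{cor}

\begin{proof}
By Theorem \ref{thmC} and Lemma \ref{lem:slice}, the open sets $\Ad(G)S_e$, for $e$ with at most $b_G$ blocks, cover $C$. Write $C$ as a finite union of compact sets, each contained in one of them, and apply Proposition \ref{prop:onescale}.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $C\subset L^\perp$ be a compact open set of regular semisimple elements that is stable under $\Ad(K')$. For large $m$, the set $\varpi^{-2m}C$ is a union of cosets of $L^\perp$. Let $\varepsilon_m$ be the sum of the $\varepsilon_\Omega$ with $\Omega\subset\varpi^{-2m}C/L^\perp$. The corresponding sum over all $\Omega\subset\varpi^{-2m}L^\perp/L^\perp$ is the idempotent attached to $K_m$. Hence
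\[
0\le\tr\pi(\varepsilon_m)\le\dim\pi^{K_m},\qquad
\vol(K_m)\,\varepsilon_m(1)=\frac{\vol(C)}{\vol(L^\perp)} .
\]
The Plancherel formula gives
\begin{equation}\label{density}
\mu_m\{\pi\mid\pi(\varepsilon_m)\ne0\}\ \ge\ \vol(K_m)\int\tr\pi(\varepsilon_m)\,d\mu_{\rm Pl}(\pi)=\frac{\vol(C)}{\vol(L^\perp)} .
\end{equation}
By Corollary \ref{cor:onescale}, for large $m$ every $\pi$ counted on the left has $b(\pi)\le b_G$. The complement of the regular semisimple set has measure zero, so the right side can be made arbitrarily close to $1$. This proves the first assertion.

For the second, it suffices to show that the $\mu_m$-measure of the supercuspidal representations stays bounded away from $0$. Suppose that $\pi$ embeds in a representation induced from a proper parabolic subgroup, and that $\pi(\varepsilon_\Omega)\ne0$. By Mackey's formula, $\varepsilon_\Omega$ acts nontrivially on the functions on $(K\cap U_Q)\backslash K$, where $U_Q$ is the unipotent radical of some proper parabolic subgroup $Q$. Its trace on that space is a multiple of its integral over $K\cap U_Q$. So $\Omega$ meets
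\[
(L\cap\mathrm{Lie}\,U_Q)^\perp=L^\perp+\mathrm{Lie}\,Q .
\]
Now take $C$ to be nonempty and to consist of regular elliptic elements. No such element lies in a proper parabolic subalgebra. Hence, for large $m$, every $\pi$ counted in \eqref{density} is supercuspidal, and \eqref{density} gives the required lower bound. \qed

\end{document}
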